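\documentclass[a4paper,envcountsame]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dwc}{\mathsf{dwc}}
\newcommand{\conv}{\mathsf{conv}}
\newcommand{\ct}{\mathsf{ct}}
\newcommand{\inter}{\mathsf{int}\,}
\newcommand{\startpara}[1]{\vskip5pt\noindent{\bf #1.}}

\title{The Decidability Threshold for Multi-objective Stochastic Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
In a multi-objective stochastic game, one player uses a randomised strategy to keep several expected total rewards above given thresholds, whatever the opponent does. Whether he can succeed was known to be decidable for two objectives in stopping games. The cases of more objectives and of non-stopping games were open, and we settle both.

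With two objectives the problem is decidable in exponential space, with no stopping assumption, as long as the rewards are integrable. A Pareto curve has at most as many extremal points as the player has memoryless deterministic strategies, and this bound is attained.

With three objectives the problem is undecidable. This holds for reachability objectives in one fixed stopping game, and for discounted rewards, with any rational discount factor, in one fixed game without stochastic states.
\end{abstract}

\section{Introduction}

A controller usually works in an environment that is partly random and partly hostile. Turn-based stochastic games model this by giving each state to the controller (Player~1), to an adversary (Player~2), or to chance. Quantities such as energy or profit are rewards attached to states and summed along a play. Since a design is rarely judged by one quantity, one is led to the \emph{multi-objective problem}: does Player~1 have a single strategy under which each of $n$ expected rewards meets its threshold against all strategies of Player~2?

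Chen et al.~\cite{CFKSW13} described the achievable thresholds by fixpoint equations over convex sets, but left decidability open. Brenguier and Forejt~\cite{BF16} proved that in \emph{stopping} games with \emph{two} objectives the Pareto curves have finitely many extremal points, and deduced decidability for that class. They asked about the general case and about a bound on the number of extremal points.

We show that the stopping assumption can be dropped and that the restriction to two objectives cannot. For two objectives we study the weighted sums of the rewards. If one memoryless strategy supports the optimal values at two weights, then the values are affine between these weights, so each strategy accounts for at most one extremal point. For three objectives we read a threshold vector as a quadratic polynomial and encode the counters of a machine in its double root. Such polynomials lie on extremal rays of a cone, which stops Player~1 from cheating by randomisation.

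\startpara{Related work}
For Markov decision processes the problem reduces to linear programming, and two-objective Pareto curves can have superpolynomially many extremal points~\cite{EKVY08}. For games it is PSPACE-hard, and undecidable if Player~1 must play deterministically~\cite{CFKSW13}. Pareto curves are computable for determined games~\cite{BF16}. Ashok et al.~\cite{ACKWW20} approximate them for any number of reachability objectives. They list decidability as open both for stopping games with more than two objectives and for general games with two. Graf, Lin and Majumdar~\cite{GLM26} treat qualitative objectives, and record the quantitative problem as still open.

We borrow several ideas. Strategies that carry a promised payoff are classical~\cite{APS90} and appear in~\cite{CFKSTU12,CFKSW13}. End components are analysed one direction at a time in~\cite{ACKWW20}. The reduction from a bound on extremal points to real arithmetic follows~\cite{BF16}. Monniaux~\cite{Mon19} placed the configurations of a counter machine on a parabola to protect them from convex hulls, in an undecidability proof for polyhedral invariants (see also~\cite{Mon26}). His systems have linear updates, whereas the equations of a game offer no linear maps other than scalings. Our main task is to simulate the necessary maps within three dimensions.

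\startpara{Our contribution}
We prove the following.
\begin{itemize}
\item In every two-objective game with integrable rewards, a Pareto curve has at most $\prod_{s\in S_\Box}|\Delta(s)|$ extremal points, the number of memoryless deterministic strategies of Player~1. The bound is attained (Thm.~\ref{thm:bound}).
\item For these games the exact threshold problem is in EXPSPACE (Thm.~\ref{thm:decide}). This covers any two reachability or safety objectives.
\item With three objectives the discounted-reward, total-reward and reachability problems are undecidable, even when only the thresholds are part of the input (Thm.~\ref{thm:undec} and Cor.~\ref{cor:reach}).
\end{itemize}

\startpara{Outline of the paper}
Sec.~\ref{sec:prelim} fixes the model. Sec.~\ref{sec:two} treats two objectives and Sec.~\ref{sec:three} treats three; they can be read independently. Two proofs are deferred to the appendix.

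\section{Preliminaries on stochastic games}\label{sec:prelim}

Vectors are compared componentwise. We put $\one=(1,\dots,1)$ and $Q=\{x\in\R^n\mid x\le 0\}$. We write $\conv(Y)$ for the convex hull of $Y$ and $\dwc(Y)=Y+Q$ for its downward closure. Let $\C$ be the class of subsets of $\R^n$ that are nonempty, closed, convex, downward closed and bounded above. It is preserved by translations, positive scalings, sums, finite intersections and convex hulls of finite unions. It is a complete metric space for the distance
\[ \inf\{c\ge0\mid Y\subseteq Y'+c\one \text{ and } Y'\subseteq Y+c\one\}. \]

\startpara{Stochastic games}
A game has a finite set $S$ of states, partitioned into $S_\Box$ (Player~1), $S_\Diamond$ (Player~2) and $S_\bigcirc$ (stochastic). Each state $s$ has a nonempty set $\Delta(s)$ of successors. A stochastic state $s$ moves to $t\in\Delta(s)$ with rational probability $\Delta(s,t)>0$. A state is \emph{terminal} if it is its own only successor.

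A \emph{strategy} of a player maps each finite path ending in one of his states to a distribution on the successors. Strategies $\pi$ of Player~1 and $\sigma$ of Player~2 define a random play $s_0s_1\dots$ from $s_0=s$, with expectation $\E^{\pi,\sigma}_s$. A game is \emph{stopping} if under all strategies a terminal state is reached almost surely.

\startpara{Total reward}
Each state has a reward vector $\varrho_s\in\mathbb{Q}^n$, which is zero in terminal states. Rewards may have either sign, so we require that their sum be integrable: there is $M$ such that
\begin{equation}\label{eq:int}
\E^{\pi,\sigma}_s\Big[\sum\nolimits_{j\ge0}\|\varrho_{s_j}\|_\infty\Big]\le M\qquad\text{for all } s,\pi,\sigma .
\end{equation}
\emph{All total-reward games in this paper satisfy~\eqref{eq:int}.} The condition holds in stopping games. It also holds for reachability and safety objectives in arbitrary games, once we record the targets already visited and pay $1$ or $-1$ at the first visit.

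A vector $z$ is \emph{achievable} from $s$ if some $\pi$ has $\E^{\pi,\sigma}_s[\sum_j\varrho_{s_j}]\ge z$ for all $\sigma$. Let $\A_s$ be the set of these vectors. It is downward closed, contains $-M\one$ and is bounded above by $M\one$, but we cannot assume that it is closed. The \emph{Pareto curve} of $s$ is the set of maximal points of the closure $\overline{\A_s}$.

An \emph{end component} is a nonempty set $U$ of states together with transitions inside $U$ that make it strongly connected and include at least one transition of each state and all transitions of each stochastic state. By~\eqref{eq:int}, rewards vanish on end components. We also use the \emph{maximum principle}. Suppose $f\colon U\to\R$ does not decrease along the chosen transitions of the players, and $f(s)\le\sum_t\Delta(s,t)f(t)$ at stochastic states. Then $f$ is constant, because its maximisers are closed under the chosen transitions.

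\startpara{Discounted reward}
For $\delta\in(0,1)$, the discounted reward is $\sum_j\delta^j\varrho_{s_j}$, and achievability is defined in the same way. In expectation this is the total reward of the game that terminates with probability $1-\delta$ after each move.

\startpara{The problems}
The \emph{total-reward problem} asks, given a game, a state $s$ and $z\in\mathbb{Q}^n$, whether $z\in\A_s$. The \emph{discounted-reward problem} asks the same for discounted reward with a rational $\delta$.

\subsection{Equations and promises}

For a family $Y=(Y_s)_{s\in S}$ of downward closed sets, define as in~\cite{CFKSW13}
\[
F(Y)_s=\varrho_s+\begin{cases}
\conv\big(\bigcup_{t\in\Delta(s)}Y_t\big)& s\in S_\Box,\\
\bigcap_{t\in\Delta(s)}Y_t& s\in S_\Diamond,\\
\sum_{t\in\Delta(s)}\Delta(s,t)\,Y_t& s\in S_\bigcirc .
\end{cases}
\]
A \emph{configuration} $(s,z)$ consists of a state and a \emph{promise} $z\in\R^n$. A \emph{step} from $(s,z)$ has two parts. Player~1 may first \emph{split} $z$, replacing it by a finitely supported random vector with mean at least $z$. Let $z'$ be the outcome. He then \emph{moves}: he assigns a promise $z^t$ to each successor $t$ so that
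\[
z'\le\varrho_s+z^t\ \text{ for all }t\quad(s\in S_\Diamond),\qquad
z'\le\varrho_s+\textstyle\sum_t\mu(t)z^t\quad(s\notin S_\Diamond).
\]
Here $\mu$ is the distribution of the next state, which he chooses if $s\in S_\Box$. If the next state is $t$, the next configuration is $(t,z^t)$.

A \emph{scheme} prescribes a step after every history. It yields random configurations $(s_k,z_k)$ for which $\sum_{j<k}\varrho_{s_j}+z_k$ is a submartingale in each component, even if Player~2 sees the promises, as we allow him to. By Kuhn's theorem~\cite{Aum64}, a scheme induces the same distribution of plays as some ordinary strategy, against every ordinary strategy of Player~2. The next lemma collects standard facts, mostly from~\cite{CFKSW13}. It is proved in Appendix~\ref{app:promise}.

\begin{lemma}\label{lem:promise}
\begin{enumerate}
\item If the promises of a scheme are bounded above, they converge almost surely. If their limit is almost surely in $Q$ against every $\sigma$, then $z_0\in\A_{s_0}$.
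\item From each $(s,z)$ with $z\in\A_s$ there is a scheme without splits, called \emph{canonical}, such that $z_k\in\A_{s_k}\cap[-M,M]^n$ for $k\ge1$, and $\lim z_k\in Q$ almost surely against every $\sigma$.
\item The sets $\A_s$ are convex, and $\A=F(\A)$.
\item For discounted reward, $\A$ is the unique solution in $\C^S$ of the equations $Y_s=\varrho_s+\delta\,(F(Y)_s-\varrho_s)$, and their right-hand side is a $\delta$-contraction.
\end{enumerate}
\end{lemma}

\section{Games with two objectives}\label{sec:two}

In this section $n=2$, $N=|S|$ and $m=\prod_{s\in S_\Box}|\Delta(s)|$.

\begin{theorem}\label{thm:bound}
The Pareto curve of every state has at most $m$ extremal points. For every $k$ there is a stopping game with $m=2^k$ in which this bound is attained.
\end{theorem}

\begin{theorem}\label{thm:decide}
The two-objective total-reward problem is in EXPSPACE, and the Pareto curves can be computed exactly.
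\end{theorem}

\startpara{Outline of the proofs}
Without the stopping assumption, $F$ can have many fixpoints, and the right one need not be the least or the greatest. Sec.~\ref{sec:cert} identifies the closures $\overline{\A_s}$ as the greatest family that has a local certificate at every weight. Sec.~\ref{sec:count} shows that certificates can be interpolated, which gives Thm.~\ref{thm:bound}. Sec.~\ref{sec:boundary} determines which boundary points are achievable, which gives Thm.~\ref{thm:decide}.

\subsection{Certificates for Pareto curves}\label{sec:cert}

We identify $x\in\R^2$ with the affine function $x(u)=(1-u)x_1+ux_2$ of the \emph{weight} $u\in[0,1]$. The order on vectors becomes the pointwise order.

Let $Y$ be nonempty, convex, downward closed and bounded above. Its \emph{support function} $h(u)=\sup_{x\in Y}x(u)$ is continuous and convex. We have $\overline Y=\{x\mid x\le h\}$, and $x\le h$ implies $x-\eta\one\in Y$ for all $\eta>0$. Every continuous convex $h$ arises in this way. If $h$ is piecewise affine, its pieces are the extremal points of $\overline Y$. Let $h^*_s$ be the support function of $\A_s$.

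Let $\pi$ be a memoryless deterministic strategy of Player~1. A nonempty set $U\subseteq S$ is a \emph{$\pi$-trap} if it contains $\pi(s)$ for each $s\in U\cap S_\Box$, all successors of each $s\in U\cap S_\bigcirc$, and some successor of each $s\in U\cap S_\Diamond$.

\begin{definition}
Let $h=(h_s)_{s\in S}$ be a family of continuous convex functions on $[0,1]$. A state $s$ is \emph{grounded} at $u$ if some $x\in Q$ has $x\le h_s$ and $x(u)=h_s(u)$. We say that $\pi$ \emph{certifies} $h$ at $u$ if:
\begin{description}
\item[(C1)] $h_s(u)-\varrho_s(u)$ is at most $h_{\pi(s)}(u)$ for $s\in S_\Box$, at most $\sum_t\Delta(s,t)h_t(u)$ for $s\in S_\bigcirc$, and at most $\min_{t\in\Delta(s)}h_t(u)$ for $s\in S_\Diamond$;
\item[(C2)] every $\pi$-trap contains a state that is grounded at $u$.
\end{description}
The family is \emph{certified} if at every $u$ some $\pi$ certifies it.
\end{definition}

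\begin{lemma}\label{lem:complete}
The family $h^*$ is certified.
\end{lemma}
\begin{proof}
Fix $u$. Call a transition from $s\in S_\Box$ to $t$ \emph{tight} if $h^*_s(u)=\varrho_s(u)+h^*_t(u)$. Since $\A=F(\A)$, each such $s$ has a tight transition, and (C1) holds for any $\pi$ that uses only tight transitions.

Mark the grounded states. Then repeatedly mark a Player~1 state with a tight transition to a marked state, a stochastic state with a marked successor, or a Player~2 state whose successors are all marked. Suppose that all states get marked. Let $\pi$ use the transitions that caused the marking, and any tight transitions in grounded states. The first marked state of a $\pi$-trap must then be grounded, so (C2) holds.

Suppose instead that some states stay unmarked. Let $\sigma$ choose an unmarked successor in each unmarked state of Player~2. Consider the graph on the unmarked states formed by the tight transitions, the stochastic transitions and those of $\sigma$. A bottom strongly connected component $U$ of this graph is an end component. So its rewards vanish, and $h^*_s(u)$ has a constant value $c$ on $U$.

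No state of $U$ is grounded. By compactness there is $\gamma>0$ such that $x(u)\le c-\gamma$ for all $s\in U$ and $x\in\overline{\A_s}\cap Q\cap[-M,M]^2$. Decreasing $\gamma$, we also have $h^*_t(u)\le c-\gamma$ for each non-tight transition from $U\cap S_\Box$ to a state $t$.

Take $s\in U$ and $z\in\A_s$. Run the canonical scheme against $\sigma$ and stop it when it leaves $U$. Then $z_k(u)$ is a bounded submartingale. If the play leaves $U$, it does so by a non-tight transition, and the final value is at most $c-\gamma$. If it stays, $\lim z_k$ lies in $\overline{\A_t}\cap Q\cap[-M,M]^2$ for some $t\in U$, and the same bound holds. Hence $z(u)\le c-\gamma$ for all $z\in\A_s$, contradicting $h^*_s(u)=c$.
\qed
\end{proof}

\begin{lemma}\label{lem:sound}
Every certified family $h$ satisfies $h\le h^*$.
\end{lemma}
\begin{proof}
Let $Y_s=\{x\mid x\le h_s\}$, and define
\[ Z^0_s=Y_s\cap Q,\qquad Z^{k+1}_s=\conv\big(Z^0_s\cup F(Z^k)_s\big),\qquad Z_s=\textstyle\bigcup_kZ^k_s. \]
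The sequence increases, so $Z_s$ is convex and $F(Z)=\bigcup_kF(Z^k)\subseteq Z$. From a promise in $Z^k_s$, Player~1 can force within $k$ moves a configuration $(t,z)$ with $z\in Y_t\cap Q$. In particular, $Z_s$ is bounded above by $M\one$. Let $g_s$ be its support function.

We claim that $h\le g$. Otherwise $d=\max_{s,u}(h_s(u)-g_s(u))$ is positive. Let $u$ be the \emph{largest} weight at which this maximum is attained, and let $U$ be the set of states attaining it at $u$. Let $\pi$ certify $h$ at $u$. We show that $U$ is a $\pi$-trap.

At Player~1 states and stochastic states this follows from (C1), because $F(Z)\subseteq Z$ gives the reverse inequalities for $g$. Let $s\in U\cap S_\Diamond$. The support function of $\bigcap_{t\in\Delta(s)}Z_t$ is the convex envelope of $\min_tg_t$. So there are successors $t_i$, weights $u_i$ and coefficients $\alpha_i>0$ with $\sum_i\alpha_i=1$, $\sum_i\alpha_iu_i=u$ and
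\[ g_s(u)\ge\varrho_s(u)+\textstyle\sum_i\alpha_i\,g_{t_i}(u_i). \]
Convexity of $h_s$, and (C1) at the weights $u_i$, give
\[ h_s(u)\le\varrho_s(u)+\textstyle\sum_i\alpha_i\,h_{t_i}(u_i). \]
Thus every pair $(t_i,u_i)$ attains $d$. By the choice of $u$ we have $u_i\le u$, hence $u_i=u$ and $t_i\in U$.

By (C2), some $s\in U$ is grounded at $u$. The vector that grounds it lies in $Z^0_s$, so $g_s(u)\ge h_s(u)$. This contradiction proves the claim.

The claim and (C1) give $Y_s-\eta\one\subseteq F(Z)_s$ for all $\eta>0$. So, after lowering a promise of $Y_s$ by $\eta\one$, Player~1 can force a configuration $(t,z')$ with $z'\in Y_t\cap Q$ in a bounded and nonzero number of moves. Starting from $z\in Y_s$, let him do this repeatedly, lowering the promise by $2^{-j}\eta\one$ in round $j\ge1$. If round $j$ ends at time $T_j$, then $T_j\ge j$ and
\[ z-\eta\one\le\E\Big[\sum\nolimits_{k<T_j}\varrho_{s_k}\Big] \]
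against every $\sigma$. Dominated convergence yields $z-\eta\one\in\A_s$. Hence $h\le h^*$.
\qed
\end{proof}

\subsection{Counting extremal points}\label{sec:count}

\begin{lemma}\label{lem:chord}
If the same $\pi$ certifies $h^*$ at $\alpha$ and at $\beta>\alpha$, then every $h^*_s$ is affine on $[\alpha,\beta]$.
\end{lemma}
\begin{proof}
Let $\ell_s$ be the affine function that agrees with $h^*_s$ at $\alpha$ and $\beta$. Let $h_s$ equal $\ell_s$ on $[\alpha,\beta]$ and $h^*_s$ elsewhere. Then $h_s$ is continuous and convex, $h_s\ge h^*_s$, and $h_s\ge\ell_s$. By Lem.~\ref{lem:sound} it suffices to show that $h$ is certified.

Outside $[\alpha,\beta]$, the certificates of $h^*$ remain valid for $h$. Inside we use $\pi$. Condition (C1) is a system of linear inequalities that holds at $\alpha$ and $\beta$, so it holds between them.

For (C2) it is enough to consider a minimal $\pi$-trap $U$. Fix a successor in $U$ for each of its Player~2 states. By minimality $U$ becomes an end component. The maximum principle at $\alpha$ and at $\beta$ shows that $\ell_s$ is the same function $\ell$ for all $s\in U$.

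Some state of $U$ is grounded for $h^*$ at $\alpha$. This gives $x\in Q$ with $x(\alpha)=\ell(\alpha)$ and $x(\beta)\le\ell(\beta)$, and therefore $\ell(0)\le x(0)\le0$. Symmetrically, a state grounded at $\beta$ gives $\ell(1)\le0$. So $\ell\in Q$, and $\ell$ grounds every state of $U$ for $h$ at every weight in $[\alpha,\beta]$.
\qed
\end{proof}

We can now prove Thm.~\ref{thm:bound}. For each of the $m$ strategies $\pi$, take the smallest closed interval containing the weights at which $\pi$ certifies $h^*$. These intervals cover $[0,1]$ by Lem.~\ref{lem:complete}. Each $h^*_s$ is affine on each of them, by Lem.~\ref{lem:chord} and continuity. So $h^*_s$ has at most $m$ pieces.

For tightness we iterate the tent map, as in~\cite{Tel16}. Let $b_0$ be terminal, and let $a_0$ have reward $(-1,1)$ and the single successor $b_0$. Let $a_1,\dots,a_k$ belong to Player~1, with reward $0$. Let $b_1,\dots,b_{k+1}$ be stochastic with uniform probabilities, where $b_j$ has reward $4^{-j}\one$. Both $a_{j+1}$ and $b_{j+1}$ have the successors $a_j$ and $b_j$. Then $m=2^k$, and $d_j=h^*_{a_j}-h^*_{b_j}$ satisfies
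\[ d_0(u)=2u-1,\qquad d_{j+1}=\tfrac12|d_j|-4^{-j-1}. \]
By induction, $d_j$ zigzags between $-4^{-j}$ and $4^{-j}$ in $2^j$ affine pieces. At each of the $2^k-1$ corners of $d_k$, one of the convex functions $h^*_{a_k}$, $h^*_{b_k}$ has a corner, and so does their average. Hence $h^*_{b_{k+1}}$ has $2^k$ pieces.
\qed

\subsection{Achieving points on the boundary}\label{sec:boundary}

The interior of the polygon $\overline{\A_s}$ is achievable. On the boundary, Player~1 might be able to keep a promise forever without fulfilling it. Promises converge, so it is enough that he can dislodge them from any point outside $Q$.

Let $h$ be certified, let $Y_s=\{x\mid x\le h_s\}$, and let $\inter Y_s\subseteq B_s\subseteq Y_s$. A \emph{$k$-plan} is a scheme for $k$ steps whose splits take at most two values and whose promises at each state $t$ lie in $B_t$. For $\rho\in(0,1]$, a configuration $(s,z)$ is \emph{$(k,\rho)$-mobile} if some $k$-plan from it ensures, against every $\sigma$ and with probability at least $\rho$, that for some $0\le j\le k$
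\[ \varrho_{s_j}\ne0\quad\text{or}\quad z_j\in\inter Y_{s_j}\quad\text{or}\quad\|z_j-z\|\ge\rho . \]
We call $(h,B)$ a \emph{witness} if there is a $1$-plan from every $(s,z)$ with $z\in B_s$, and
\begin{description}
\item[(M)] for all $s\in S$ and $p\notin Q$ there is $\rho>0$ such that $(s,z)$ is $(2N,\rho)$-mobile whenever $z\in B_s$ and $\|z-p\|\le\rho$.
\end{description}

\begin{lemma}\label{lem:witness}
If $(h,B)$ is a witness, then $B_s\subseteq\A_s$ for all $s$.
\end{lemma}
\begin{proof}
Player~1 plays in blocks of $2N$ steps. At the start of a block he picks a plan that shows mobility with at least half the supremum of the possible $\rho$, or any plan if there is no such $\rho$. If a promise enters $\inter Y$, it is achievable by Lem.~\ref{lem:sound}, and he switches to a canonical scheme.

The promises are bounded above, so they converge almost surely to some random $p$. After a switch, $p\in Q$ almost surely. Consider the event that there is no switch and $p\notin Q$. On this event, (M) gives a rational $\rho>0$ such that all late blocks use plans with parameter at least $\rho$. By the conditional Borel--Cantelli lemma, almost surely on this event infinitely many blocks contain a nonzero reward or move the promise by at least $\rho$. The first is excluded by~\eqref{eq:int} and the second by convergence. So $p\in Q$ almost surely, and Lem.~\ref{lem:promise} applies.
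\qed
\end{proof}

\begin{lemma}\label{lem:mobile}
The pair $(h^*,\A)$ is a witness.
\end{lemma}

The proof is in Appendix~\ref{app:mobile}. Its idea is that, near a point, the boundary of a polygon consists of two rays. If (M) failed along a ray, the position of the promise on that ray would be a nonnegative supermartingale, and Player~2 could keep it close to $p$ forever with positive probability.

We now prove Thm.~\ref{thm:decide}. By Thm.~\ref{thm:bound}, $\overline{\A_s}$ has at most $m+1$ edges, two of them unbounded. By convexity, $\A_s$ meets each edge in an interval. Lem.~\ref{lem:witness} and~\ref{lem:mobile} therefore show that $z\in\A_{s_0}$ if and only if there is a witness $(h,B)$ such that $z\in B_{s_0}$, each $h_s$ is a maximum of $m$ affine functions, and each $B_s$ is the union of $\inter Y_s$ with at most $m+1$ intervals.

This is a first-order sentence over $(\R,+,\cdot,\le)$. The pair $(h,B)$ is described by $O(mN)$ real parameters. Being certified is expressed by listing all strategies $\pi$ and their traps. A $2N$-plan is a tree with at most $(2N)^{2N}$ leaves, and the probability it guarantees is computed by backward induction, with one variable per node. The sentence thus has exponential size and a bounded number of quantifier alternations. Sentences with boundedly many alternations are decidable in space polynomial in their size~\cite{Ren92}, which gives EXPSPACE.

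Finally, $h^*$ is definable as the greatest certified family with at most $m$ pieces per state. Quantifier elimination yields its pieces, which are the extremal points of the Pareto curves, as real algebraic numbers.
\qed

\section{Games with three objectives}\label{sec:three}

In this section $n=3$, and we fix a rational $\delta\in(0,1)$.

\begin{theorem}\label{thm:undec}
There are a game without stochastic states and a state $s$ such that the set of vectors in $\mathbb{Q}^3$ achievable from $s$, for the reward discounted by $\delta$, is $\Pi^0_1$-complete.
\end{theorem}

\begin{corollary}\label{cor:reach}
The three-objective total-reward problem is undecidable. This holds for a fixed stopping game in which the objectives are the probabilities of reaching three terminal states.
\end{corollary}
\begin{proof}
Take the game for $\delta=\frac12$. Choose a rational $c>0$ such that all entries of the vectors $\varrho'_s=c\varrho_s+\frac14\one$ lie in $[0,\frac13]$. Before each visit to a state $s$, including the first, insert a stochastic state. It continues to $s$ with probability $\frac12$, goes to a new terminal state $t_i$ with probability $(\varrho'_s)_i/2$ for $i=1,2,3$, and otherwise goes to a fourth terminal state. If a pair of strategies has expected discounted reward $x$, it reaches $t_i$ with probability $\frac c2x_i+\frac14$.
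\qed
\end{proof}

\startpara{Outline of the proof of Thm.~\ref{thm:undec}}
Let $I=[1,2]$. We identify $x\in\R^3$ with the polynomial $x(v)=x_1+x_2v+x_3v^2$, and put
\[ P(u)=(-u^2,\,2u,\,-1),\qquad K=\{x\mid x(v)\le0\text{ for all }v\in I\}. \]
Thus $P(u)$ is the polynomial $-(v-u)^2$, and $K$ is a closed convex cone containing $Q$. The \emph{contact set} of $X\subseteq K$ is
\[ \ct(X)=\{u\in I\mid x(u)=0\text{ for some }x\in X\setminus\{0\}\}. \]
We have $\ct(Q)=\emptyset$, and positive scalings preserve contact sets. For convex subsets of $K$,
\begin{equation}\label{eq:ct}
\ct(\conv(X\cup X'))=\ct(X)\cup\ct(X'),\qquad \ct(X\cap X')\subseteq\ct(X)\cap\ct(X').
\end{equation}
So convex hulls create no new contact points, and the two players supply disjunction and conjunction.

Sec.~\ref{sec:systems} turns systems of equations into games. Sec.~\ref{sec:change} applies an affine map to the contact point, at the cost of rescaling $P(u)$. Sec.~\ref{sec:scale} restores the scale, and Sec.~\ref{sec:machine} simulates a counter machine.

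\subsection{From equations to games}\label{sec:systems}

Call a set \emph{realisable} if it is the achievable set of a state in a game without stochastic states, for the discount factor $\delta$. Positive rational multiples of realisable sets are realisable, by scaling the rewards. The downward closure of a rational polytope is realisable, by letting Player~1 choose a vertex.

An \emph{expression} is built from variables and realisable constants by three operations: translation by a rational vector, intersection, and convex hull of a finite union. Put $\varepsilon=\delta^{15}$.

\begin{lemma}\label{lem:system}
Let $\Phi_1,\dots,\Phi_l$ be expressions of depth at most $15$ in $l$ variables. The system $X_i=\Phi_i(\varepsilon X_1,\dots,\varepsilon X_l)$ has a unique solution in $\C^l$, and it consists of realisable sets. Moreover, with $Y$ ranging over $\C^l$:
\begin{enumerate}
\item if all $\Phi_i(\varepsilon Y)$ lie in $K$ whenever all $Y_j$ do, then $X_i\subseteq K$ for all $i$;
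\item if $D_1,\dots,D_l$ are bounded sets, and $D_i\subseteq\Phi_i(\varepsilon Y)$ for all $i$ whenever $D_j\subseteq Y_j$ for all $j$, then $D_i\subseteq X_i$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operations are monotone and nonexpansive. So $Y\mapsto\Phi(\varepsilon Y)$ is a monotone contraction, and its iterates converge to a unique fixpoint $X$. For item~1, iterate from $Y_i=Q$. For item~2, let $Y_i$ be the least set in $\C$ containing $X_i\cup D_i$. Then $Y\subseteq\Phi(\varepsilon Y)$, so the iterates increase and $Y\subseteq X$.

To build the game, pad the expressions with translations by $0$ until all variables occur at depth exactly $15$. Convex hulls become Player~1 states and intersections become Player~2 states, all with reward $0$. A translation by $e$ at depth $d$ becomes a state with one successor and reward $\delta^{-d}e$. A constant $Z$ at depth $d$ becomes a copy of a game realising $\delta^{-d}Z$. An occurrence of the $j$-th variable is identified with the root of $\Phi_j$.

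Assign to each node at depth $d$ the value of its subexpression, multiplied by $\delta^{-d}$. This is consistent with the identifications, as $\delta^{-15}\varepsilon X_j=X_j$. It solves the equations of Lem.~\ref{lem:promise}.4, so these are the achievable sets.
\qed
\end{proof}

\subsection{Changing the variable}\label{sec:change}

A \emph{substitution} is an affine map $g\colon J\to I$ with rational coefficients and slope $a>0$, where $J\subseteq I$ is a closed interval with distinct rational endpoints.

\begin{lemma}\label{lem:gamma}
For every substitution $g$ there is an expression $\Gamma_g$ of depth $10$ such that for all $X\in\C$ and $u\in J$:
\begin{enumerate}
\item if $X\subseteq K$, then $x(u)\le0$ for all $x\in\Gamma_g(X)$, and equality for some $x\neq0$ implies $g(u)\in\ct(X)$;
\item if $\varepsilon P(g(u))\in X$, then $\theta P(u)\in\Gamma_g(X)$ for all $0\le\theta\le\varepsilon a^2/512$.
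\end{enumerate}
\end{lemma}
\begin{proof}
We change the basis of the space of quadratic polynomials, one element at a time:
\[
b^0=(1,v,v^2),\quad b^1=(1,\tfrac g8,v^2),\quad b^2=(1,\tfrac g8,\tfrac{g^2}8),\quad b^3=(\tfrac18,\tfrac g8,\tfrac{g^2}8).
\]
All entries are positive on $J$. The bases $b^{i-1}$ and $b^i$ differ only in position $j_i$, where $(j_1,j_2,j_3)=(2,3,1)$. The difference $f_i=b^{i-1}_{j_i}-b^i_{j_i}$ is positive on $J$, because $v$ and $g(v)$ lie in $[1,2]$.

Write $\langle x,b\rangle=\sum_jx_jb_j$, and define $y^i(u)\in\R^3$ by $\langle y^i(u),b^i\rangle=-(v-u)^2$. Since $(v-u)^2=a^{-2}(g(v)-g(u))^2$, we have $y^0(u)=P(u)$ and $y^3(u)=8a^{-2}P(g(u))$. For $i=1,2,3$, coordinate $j_i$ of $y^{i-1}(u)$ equals $2u$, $-1$ and $-a^{-2}g(u)^2$, respectively. We write it as $\gamma_i\mu_i(u)$, where
\[ (\gamma_1,\gamma_2,\gamma_3)=(2,-1,-a^{-2})\qquad\text{and}\qquad 1\le\mu_i(u)\le4\ \text{ on }J. \]

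Put $\theta_3=\varepsilon a^2/8$, $\theta_{i-1}=\theta_i/4$ and $c_i=\theta_i\gamma_i$. Define $e^i\in\mathbb{Q}^3$ by $\langle e^i,b^i\rangle=c_if_i$. Every $x\in\R^3$ then satisfies the polynomial identity
\begin{equation}\label{eq:pivot}
\langle x,b^{i-1}\rangle=\langle x+e^i,b^i\rangle+(x_{j_i}-c_i)\,f_i .
\end{equation}
The points $x^i(u)=\theta_i\,y^{i-1}(u)/\mu_i(u)$, for $u\in J$, form a bounded set and all have $c_i$ in coordinate $j_i$. Let $H_i$ be the downward closure of a rational point that dominates them and also has $c_i$ in coordinate $j_i$. Define
\[
W_3=\conv(Q\cup X),\qquad W_{i-1}=\conv\big(Q\cup(H_i\cap(W_i-e^i))\big),\qquad\Gamma_g(X)=W_0 .
\]

For item~1 we show, for $i=3,2,1,0$, that $\langle x,b^i\rangle(u)\le0$ on $W_i$, and that equality for some $x\ne0$ implies $g(u)\in\ct(X)$. This property is preserved by taking the convex hull with $Q$, since $\langle x,b^i\rangle(u)<0$ on $Q\setminus\{0\}$. For $i=3$ it follows from $\langle x,b^3\rangle(u)=x(g(u))/8$.

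For the inductive step let $x\in H_i\cap(W_i-e^i)$. Both terms on the right of~\eqref{eq:pivot} are nonpositive at $u$. If their sum vanishes at $u$, then $x_{j_i}=c_i$, so $\langle x+e^i,b^i\rangle$ and $\langle x,b^{i-1}\rangle$ are the same polynomial. If $x\ne0$, this polynomial is nonzero, and the induction hypothesis applies to $x+e^i\in W_i$.

For item~2 we show that $\theta y^i(u)\in W_i$ for $0\le\theta\le\theta_i$. This holds for $i=3$, because $\theta_3y^3(u)=\varepsilon P(g(u))$. Assume it for $i$. By~\eqref{eq:pivot},
\[ x^i(u)+e^i=\theta_i\,y^i(u)/\mu_i(u)\in W_i . \]
So $W_{i-1}$ contains $x^i(u)$ as well as $0$, and $\theta_i/\mu_i(u)\ge\theta_{i-1}$ completes the step. Finally, $\theta_0=\varepsilon a^2/512$.
\qed
\end{proof}

\subsection{Restoring the scale}\label{sec:scale}

For $J=[\alpha,\beta]\subseteq I$, let $R$ be the polynomial $-(v-\alpha)(v-\beta)$, and put
\[ T_J=\dwc\big(\conv\{P(\alpha),R,P(\beta)\}\big). \]
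This set contains $P(u)$ for all $u\in J$, because
\[ P((1-t)\alpha+t\beta)=(1-t)^2P(\alpha)+2t(1-t)R+t^2P(\beta). \]
Inspecting the three vertices shows that every $x\in T_J$ satisfies
\begin{equation}\label{eq:T}
x_1\le-1,\qquad x_2\le4,\qquad x_3\le-1,\qquad x(v)<0\ \text{ for }v\in I\setminus J .
\end{equation}

Steep substitutions gain scale rather than lose it. This lets us generate a whole arc of a parabola.

\begin{lemma}\label{lem:parabola}
There is a realisable set $E\subseteq K$ that contains $P(u)$ for all $u\in I$, and whose points satisfy $x_1\le-1$ and $x_3\le-1$.
\end{lemma}
\begin{proof}
Choose an integer $r$ with $\varepsilon r^2\ge512$. Divide $I$ into intervals $J_1,\dots,J_r$ of equal length, and let $g_i$ be the substitution of slope $r$ that maps $J_i$ onto $I$. Let $E$ solve
\[ E=\conv\Big(\bigcup\nolimits_i\big(T_{J_i}\cap\Gamma_{g_i}(\varepsilon E)\big)\Big). \]
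By Lem.~\ref{lem:gamma}.1 and~\eqref{eq:T}, the right-hand side maps subsets of $K$ to subsets of $K$. By Lem.~\ref{lem:gamma}.2, it maps supersets of $P(I)$ to supersets of $P(I)$. Lem.~\ref{lem:system} gives $P(I)\subseteq E\subseteq K$. The bounds on the coordinates come from~\eqref{eq:T}.
\qed
\end{proof}

\begin{remark}
The analogue of Thm.~\ref{thm:bound} already fails here. For $1<u<2$, the points of $E$ that vanish at $u$ have a double root there, so they are of the form $tP(u)$ with $t\ge1$. Hence all these $P(u)$ are extremal and maximal in $E$.
\end{remark}

Mixing with a large multiple of $E$ compensates for any loss of scale.

\begin{lemma}\label{lem:lambda}
For every substitution $g\colon J\to I$ there is an expression $\Lambda_g$ of depth $13$ such that for all $X\in\C$:
\begin{enumerate}
\item if $X\subseteq K$, then $\Lambda_g(X)\subseteq K$ and $\ct(\Lambda_g(X))\subseteq\{u\in J\mid g(u)\in\ct(X)\}$;
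\item if $u\in J$ and $\varepsilon P(g(u))\in X$, then $P(u)\in\Lambda_g(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta=\min(1,\varepsilon a^2/512)$, and put
\[ X'=\theta T_J\cap\Gamma_g(X),\qquad\Lambda_g(X)=T_J\cap\conv(3E\cup X'). \]
In item~2, the point $P(u)\in T_J$ lies on the segment from $\theta P(u)\in X'$ to $3P(u)\in3E$.

In item~1, Lem.~\ref{lem:gamma}.1 and~\eqref{eq:T} show that $X'\subseteq K$, and that every $u\in\ct(X')$ has $u\in J$ and $g(u)\in\ct(X)$. In particular, $\Lambda_g(X)\subseteq K$. Suppose that $x\in\Lambda_g(X)$ vanishes at $u\in I$. Then $x\notin3E$, since otherwise $x(u)\le-3+4u-3u^2<0$. So $x$ is a convex combination that gives positive weight to some $x'\in X'$. This $x'$ vanishes at $u$, and it is nonzero because $x'_3\le-\theta$. Thus $u\in\ct(X')$.
\qed
\end{proof}

\subsection{Simulating a counter machine}\label{sec:machine}

The \emph{code} of the counter values $(k,l)\in\mathbb{N}^2$ is
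\[ [k,l]=1+2^{-k}3^{-l}\in(1,2]. \]
For $c\in\{\frac13,\frac12,1,2,3\}$, write $\Lambda_c$ for $\Lambda_g$, where $g(v)=1+c(v-1)$ on $J=[1,1+\min(1,1/c)]$. For counter $i\in\{1,2\}$, the map with $c=1/(i+1)$ increments it. The map with $c=i+1$ decrements it if it is positive.

We first construct the tests. Let $O=\dwc\{P(2)\}$, so that $O\subseteq K$ and $\ct(O)=\{2\}$. Define
\begin{gather*}
Z_1=\conv(O\cup\Lambda_3(\varepsilon Z_1)),\qquad Z_2=\conv(O\cup\Lambda_2(\varepsilon Z_2)),\\
V=\conv(O\cup\Lambda_2(\varepsilon V)\cup\Lambda_3(\varepsilon V)).
\end{gather*}
By Lem.~\ref{lem:system} and~\ref{lem:lambda}, these are realisable subsets of $K$.

\begin{lemma}\label{lem:tests}
For $u\in(1,2]$, the conditions $P(u)\in V$ and $u\in\ct(V)$ are each equivalent to $u$ being a code. The same holds for $Z_i$ and the codes in which counter $i$ is zero.
\end{lemma}
\begin{proof}
If $u$ is a code, then $P(u)\in V$ by induction on $k+l$ and Lem.~\ref{lem:lambda}.2. This in turn implies $u\in\ct(V)$.

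Let $u\in\ct(V)$ with $u>1$. By~\eqref{eq:ct} and Lem.~\ref{lem:lambda}.1, either $u=2$, or multiplying $u-1$ by $2$ or by $3$ gives another point of $\ct(V)$. As $\ct(V)\subseteq I$, repeating this must lead to $2$. So $u$ is a code. The proof for $Z_i$ is the same with a single multiplier.
\qed
\end{proof}

Take a deterministic two-counter machine, and introduce a variable $X_q$ for each location $q$.
\begin{itemize}
\item If $q$ halts, put $X_q=Q$.
\item If $q$ increments counter $i$ and goes to $q'$, put $X_q=\Lambda_{1/(i+1)}(\varepsilon X_{q'})$.
\item If $q$ goes to $q'$ when counter $i$ is zero, and otherwise decrements it and goes to $q''$, put
\[ X_q=\conv\Big(\big(Z_i\cap\Lambda_1(\varepsilon X_{q'})\big)\ \cup\ \Lambda_{i+1}(\varepsilon V\cap\varepsilon X_{q''})\Big). \]
\end{itemize}
All depths are at most $15$, so the solution consists of realisable subsets of $K$.

\begin{lemma}\label{lem:machine}
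$P([k,l])\in X_q$ if and only if the machine runs forever from $(q,k,l)$.
\end{lemma}
\begin{proof}
Let $D_q$ be the set of points $P([k,l])$ for which the run from $(q,k,l)$ is infinite. Lem.~\ref{lem:lambda}.2 and Lem.~\ref{lem:tests} show that these sets satisfy the hypothesis of Lem.~\ref{lem:system}.2. So $D_q\subseteq X_q$.

Conversely, $P([k,l])\in X_q$ implies $[k,l]\in\ct(X_q)$. We show that a configuration with the latter property is not halting, and that its successor has the same property. It is not halting because $\ct(Q)=\emptyset$. For an increment, apply Lem.~\ref{lem:lambda}.1.

For a test, let $u=[k,l]$. By~\eqref{eq:ct} and Lem.~\ref{lem:lambda}.1 there are two cases. In the first, $u\in\ct(Z_i)\cap\ct(X_{q'})$. Then counter $i$ is zero by Lem.~\ref{lem:tests}, and the successor is $(q',k,l)$. In the second, $u'=1+(i+1)(u-1)$ lies in $\ct(V)\cap\ct(X_{q''})$. Then $u'$ is a code, so counter $i$ is positive and $u'$ encodes the decremented counters. In both cases the successor has the property, so the run is infinite.
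\qed
\end{proof}

We can now prove Thm.~\ref{thm:undec}. There is a two-counter machine for which the set of initial counter values leading to termination is $\Sigma^0_1$-complete~\cite{Min67}. Take the game that realises $X_q$ for its initial location $q$. By Lem.~\ref{lem:machine}, achievability in this game is $\Pi^0_1$-hard.

For the upper bound, iterate the contraction of Lem.~\ref{lem:promise}.4 from $Q$. The iterates are computable rational polyhedra, and they converge at a known rate to the closed sets $\A_s$. Non-achievability is therefore semi-decidable.
\qed

\section{Conclusions}

The multi-objective problem for stochastic games with integrable rewards is decidable for two objectives and undecidable from three on. Stopping is not needed on the decidable side, and neither stopping nor discounting helps on the other. The approximation algorithms of~\cite{CFKSW13,ACKWW20} therefore cannot be made exact in general.

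We have not determined the exact complexity of the two-objective problem. Thm.~\ref{thm:bound} shows that Pareto curves can be exponentially large, but this gives no lower bound for deciding a single threshold. We have also not considered games in which an expected total reward can be infinite.

\appendix

\section{Promises (proof of Lem.~\ref{lem:promise})}\label{app:promise}

\noindent\textbf{1.}
By~\eqref{eq:int}, the submartingale $\sum_{j<k}\varrho_{s_j}+z_k$ is bounded above by an integrable variable, so it converges almost surely. The sum of the rewards converges too, and hence so does $z_k$. Fatou's lemma gives $z_0\le\E[\sum_j\varrho_{s_j}]+\E[\lim z_k]$, and the claim follows.

\medskip\noindent\textbf{2.}
Let $\pi$ achieve $z$. After a finite path $\lambda$, let component $i$ of the promise be the infimum, over the strategies of Player~2, of the $i$-th expected reward from the last state of $\lambda$ on, when Player~1 continues with $\pi$. This vector lies in $[-M,M]^n$ and is achieved by the continuation of $\pi$. Player~2 can choose his continuations independently after different successors, so these promises satisfy the inequalities of a move. The first promise is at least $z$, and we may lower it to $z$. Against any $\sigma$, the promise $z_k$ is at most
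\[ \E\Big[\sum\nolimits_{j}\varrho_{s_j}\ \Big|\ s_0\dots s_k\Big]-\sum\nolimits_{j<k}\varrho_{s_j}, \]
which tends to $0$ almost surely by L\'evy's upward theorem.

\medskip\noindent\textbf{3.}
The first step of a canonical scheme shows $\A\subseteq F(\A)$. A split or a single step, followed by canonical schemes, shows by item~1 that $\A_s$ is convex and that $F(\A)\subseteq\A$.

\medskip\noindent\textbf{4.}
The map $F$ is monotone and commutes with adding $c\one$ to all sets. So the right-hand side is a $\delta$-contraction, with a unique fixpoint $Y\in\C^S$. Item~3, applied to the game that terminates with probability $1-\delta$ after each move, shows that $\A$ solves the same equations. It is therefore at distance $0$ from $Y$, and $\A\subseteq Y$ as $Y$ is closed. Conversely, Player~1 can keep his promises in $Y$ until termination and promise $0$ from then on. Item~1 gives $Y\subseteq\A$.
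\qed

\section{Mobility of achievable promises (proof of Lem.~\ref{lem:mobile})}\label{app:mobile}

Here $Y_s=\overline{\A_s}$ and $B_s=\A_s$. Since $\A=F(\A)$, every plan can be extended by further steps without splits. In particular $1$-plans exist, and mobility is monotone in $k$. It remains to prove (M).

We repeatedly use the following consequence of the triangle inequality. Suppose a step from $(s,z)$ leads, whatever Player~2 does and with probability at least $\theta$, to a configuration that is $(k,\rho)$-mobile or whose promise is at distance at least $\rho$ from $z$. Then $(s,z)$ is $(k+1,\theta\rho/2)$-mobile. Fix $p\notin Q$.

\startpara{Step 1: the point $p$}
We claim that if $p\in\A_s$, then for some $\rho>0$ a plan without splits shows that $(s,p)$ is $(N,\rho)$-mobile.

Let $U_k$ be the set of states $s$ with $p\in\A_s$ for which no $k$-plan without splits shows mobility of $(s,p)$, for any $\rho>0$. These sets decrease, so $U_k=U_{k+1}$ for some $k\le N$. Call this set $U$.

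Let $s\in U$, and consider any step from $(s,p)$ within $\A$ that has no split. If $s\in S_\Diamond$, some successor lies in $U$ and receives the promise $p$. If $s\notin S_\Diamond$, this holds for every successor of positive probability. Indeed, otherwise we would have $s\notin U_{k+1}$. So against the canonical scheme from $(s,p)$, Player~2 can keep the promise equal to $p$ forever. This contradicts Lem.~\ref{lem:promise}.2. Hence $U=\emptyset$, which proves the claim.

\startpara{Step 2: a ray from $p$}
Fix a weight $u$ and a vector $d\ne0$ with $d(u)=0$. Put $p_\tau=p+\tau d$, and let $L=\{x\mid x(u)=p(u)\}$ be the line through these points. Call $s$ \emph{relevant} if $h^*_s(u)=p(u)$ and $p_\tau\in\A_s$ for all small $\tau>0$. We claim that for each relevant $s$ there is $\rho>0$ such that $(s,p_\tau)$ is $(2N,\rho)$-mobile for all small $\tau>0$.

Now let $U_k$ be the set of relevant states for which this fails with $k$ in place of $2N$. Choose $k$ with $N\le k\le2N$ and $U_k=U_{k+1}$, and call this set $U$. Suppose that it is nonempty. Every $s\in U$ has $\varrho_s=0$, together with the following properties.

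\begin{enumerate}
\item[(a)] \emph{$p\notin\A_s$.} Otherwise Player~1 could split $p_\tau$ evenly into $p$ and $p_{2\tau}$ and use Step~1. By convexity, it follows that $\A_s\cap L\subseteq\{p_\tau\mid\tau>0\}$. Since $\A_s$ is downward closed, it also follows that $d$ has a negative component.

\item[(b)] \emph{If $s\in S_\Diamond$, some successor is in $U$.} For small $\tau>0$, the point $p_\tau$ lies in $\A_t$ for every successor $t$. If $t$ is not relevant, then $L$ does not support $Y_t$, so these points lie in $\inter Y_t$. If no successor were in $U_k$, passing on $p_\tau$ unchanged would therefore show $s\notin U_{k+1}$.

\item[(c)] \emph{If $s\in S_\Box$, every successor $t$ with $p\in\overline{\A_t\cap L}$ is in $U$.} We have $\A_t\subseteq\A_s$, so $t$ is relevant by (a). If $t\notin U_k$, moving to $t$ with the promise $p_\tau$ would show $s\notin U_{k+1}$.

\item[(d)] \emph{If $s\in S_\bigcirc$, all successors are in $U$.} With $L_t=\{x\mid x(u)=h^*_t(u)\}$ we have
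\[ \A_s\cap L=\textstyle\sum_t\Delta(s,t)\,(\A_t\cap L_t). \]
So each $\A_t\cap L_t$ is a nonempty interval with an endpoint $p^t$ in direction $-d$, and $p=\sum_t\Delta(s,t)p^t$. By (a), the set $T$ of successors with $p^t\notin\A_t$ is nonempty. Let $c=1/\sum_{t\in T}\Delta(s,t)$. For small $\tau$, we get a step from $(s,p_\tau)$ within $\A$ by assigning $p^t+c\tau d$ to each $t\in T$, and $p^t$ to each other successor.

As $s\in U_{k+1}$, this step cannot move the promise by a distance that stays bounded away from $0$. So $p^t=p$ for all $t$. By Step~1, no successor can then lie outside $T$. Hence $c=1$, and all successors are relevant and receive $p_\tau$. They must all lie in $U_k$.
\end{enumerate}

Choose $\gamma>0$ so small that the segment $\{p_\tau\mid0\le\tau\le\gamma\}$ misses $Q$, and misses every $\A_t$ with $p\notin\overline{\A_t\cap L}$. Take $s\in U$ and $0<\tau_0<\gamma$ with $p_{\tau_0}\in\A_s$. Run the canonical scheme from $(s,p_{\tau_0})$, let Player~2 stay in $U$ using (b), and stop when the play leaves $U$.

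By (b) and (d), the play can leave $U$ only from a Player~1 state, and there $\A_t\subseteq\A_s$. So every promise up to and including the exit satisfies $z_j(u)\le p(u)$. Since $z_j(u)$ is a submartingale starting at $p(u)$, equality holds throughout. By (a), we get $z_j=p_{\tau_j}$ with $\tau_j>0$. As $z_j$ is a submartingale and $d$ has a negative component, $\tau_j$ is a supermartingale.

By the maximal inequality for nonnegative supermartingales, with probability at least $1-\tau_0/\gamma>0$ we have $\tau_j\le\gamma$ for all $j$. On this event the play never leaves $U$, by (c) and the choice of $\gamma$, and $\lim z_j\notin Q$. This contradicts Lem.~\ref{lem:promise}.2. So $U=\emptyset$, which proves the claim.

\startpara{Step 3: a neighbourhood of $p$}
Fix a state $s$. By Thm.~\ref{thm:bound}, $Y_s$ is a polygon. A point of $\A_s$ close enough to $p$ therefore lies in $\inter Y_s$, equals $p$, or lies on one of at most two rays from $p$ along edges of $Y_s$.

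Interior points are mobile by definition, and $p$ is covered by Step~1. If $\A_s$ meets one of the rays arbitrarily close to $p$, then by convexity $s$ is relevant for that ray, and Step~2 applies. Taking $\rho$ small enough for these finitely many cases gives (M).
\qed

\end{document}
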